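\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\ab}{\mathrm{ab}}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qst}[thm]{Question}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\title{Braid Patterns and the Quotients of Groups of Area-Preserving Homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

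\begin{document}
\maketitle

\begin{abstract}
We determine all quotients of the group of compactly supported area-preserving homeomorphisms of the disc, and more generally of the kernel of the mass flow on a compact oriented surface. The proper quotients are exactly the cotorsion abelian groups of cardinality at most the continuum, and the abelianisation modulo torsion is isomorphic to $\prod_\N\Z/\bigoplus_\N\Z$. In particular these groups have subgroups of every finite index and are not generated by flows. The main tool is a quasimorphism with integer coefficients, which counts the occurrences of given braid words performed by discs of prescribed areas.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $\D$ be the open unit disc with an area form $\omega$, and let $\Ham_c(\D,\omega)$ be its group of compactly supported Hamiltonian diffeomorphisms. The quotients of this group have been known since the work of Banyaga \cite{ban}: every non-trivial normal subgroup contains the kernel of the Calabi homomorphism, so the proper quotients are the quotients of $\R$. We solve the same problem for homeomorphisms.

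Let $\Sigma$ be a compact connected oriented surface, possibly with boundary, with an area form $\omega$. Denote by $G(\Sigma)$ the group generated by the area-preserving homeomorphisms which are compactly supported in open discs in the interior of $\Sigma$. By Fathi \cite{fat}, this is the kernel of the mass flow homomorphism. For the disc it consists of all compactly supported area-preserving homeomorphisms, and for the sphere of all those preserving area and orientation.

Fathi proved that the analogous groups are simple in dimension at least three, and asked about dimension two. The answer is negative. This was shown in \cite{chs1} for the disc and in \cite{chs2} for the sphere (see also \cite{ps1}), and then for all compact oriented surfaces in \cite{chmss1}, the paper which introduced Link Floer Homology. Further normal subgroups appear in \cite{ler,chmss2,mt}.

Every proper quotient of $G(\Sigma)$ is abelian, so what remains is to understand the abelianisation $G(\Sigma)^{\ab}$. For the disc and the sphere, \cite[Section 1.6]{chmss2} records that it contains a copy of $\R$ and has the cardinality of the continuum, and that nothing else is known. The authors ask there whether Banyaga's isomorphism with $\R$ has a counterpart. To our knowledge no non-trivial finite quotient had been found.

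Our tool is a quasimorphism with values in the normed abelian group
\[
V=L^1([0,1]\times\N;\Z)
\]
of integer-valued integrable functions, where $\N=\{1,2,\dots\}$ carries the counting measure. A map $Q$ from a group to $V$ is a \textbf{quasimorphism} if $\norm{Q(gh)-Q(g)-Q(h)}$ is bounded, and the least bound is its defect.

\subsection{Braid Groups}

A Hamiltonian diffeomorphism of $\D$ which permutes $k$ disjoint discs has a braid type in the braid group $\mathcal B_k$. Morabito \cite{mor} showed that a quasimorphism built from Link Floer Homology recovers the linking number of this braid, provided the discs have equal and sufficiently large area. He asked whether finer invariants of braids are also seen by Hofer-Lipschitz, $C^0$-continuous quasimorphisms on the whole group. Polterovich and Shelukhin \cite{ps2} have since bounded the Hofer norm from below by non-abelian invariants of such braids.

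We also measure a map by the braiding of discs of definite area, but we give up Hofer continuity and ask for integrality instead. We cut the infinite braid
\[
\sigma_1^{4}\sigma_2^{-6}\sigma_1^{8}\sigma_2^{-10}\cdots
\]
on three strands into words indexed by $v\in\N$. For an arbitrary area-preserving homeomorphism, we count how often three discs of given areas perform the $v$-th word. These discs may have any shape and position, and need not be invariant. Since the counts are integers, they can be reduced modulo a prime.

\subsection{The Main Results}

Write $\cc$ for the cardinality of the continuum. A quotient is proper if it is taken by a non-trivial normal subgroup.

\begin{defn}
An abelian group $H$ is \textbf{cotorsion} if $\Ext(\Q,H)=0$. Equivalently, $\Ext(J,H)=0$ for every torsion-free abelian group $J$ \cite[\S54]{fuc}.
\end{defn}

Abelian groups which are divisible, of bounded exponent, or compact are cotorsion. The group $\Z$ is not.

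\begin{thm}\label{thm:quot}
A group is a proper quotient of $G(\Sigma)$ if and only if it is a cotorsion abelian group of cardinality at most $\cc$.
\end{thm}

\begin{thm}\label{thm:ab}
The quotient of $G(\Sigma)^{\ab}$ by its torsion subgroup is isomorphic to $\prod_\N\Z/\bigoplus_\N\Z$.
\end{thm}

\begin{cor}\label{cor}
For each $k\ge2$, the group $G(\Sigma)$ has $2^{\cc}$ normal subgroups of index $k$. It is generated neither by its $k$-th powers nor by its one-parameter subgroups, and its abelianisation is not isomorphic to $\R$.
\end{cor}

These results come from the following construction. Let $u_n\in V$ be the indicator function of $[0,1]\times\{1,\dots,n\}$.

\begin{thm}\label{thm:qm}
Let $\Sigma$ be closed, let $\GG$ be the group of all its area-preserving homeomorphisms, and let $B\subset\Sigma$ be an open disc. There is a quasimorphism $Q:\GG\to V$ such that:
\begin{itemize}
\item $Q$ vanishes on a $C^0$-neighbourhood of the identity;
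\item for every $n$ there is $r\in\Ham_c(B,\omega)$ with $Q(r)=u_n$.
\end{itemize}
\end{thm}

The point is that $u_n$ is at distance $n$ from $kV$ for every $k\ge2$, while the defect does not depend on $n$. No Floer theory is used in the proof.

\begin{rem}
Our arc graphs are modelled on the fine curve graph of Bowden, Hensel and Webb \cite{bhw}, which Jia and Webb \cite{jw} adapted to area-preserving maps of the sphere. Their hyperbolicity is proved with the unicorn arcs of \cite{hpw}; compare also \cite{kop}. Averaging over configurations is due to Gambaudo and Ghys \cite{gg}. Counting subwords goes back to Rhemtulla \cite{rhe} and Brooks \cite{bro}, and is used in \cite{rhe,bbf} to bound verbal length from below. The passage from a sequence of quasimorphisms to a homomorphism follows \cite{chmss2}, and the proof of the cotorsion property is familiar from wild topology \cite{hh}. What we add is a way to average over configurations without losing integrality.
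\end{rem}

\subsection{Further directions}

We do not determine the torsion subgroup in Theorem \ref{thm:ab}.

\begin{qst}
Is $G(\Sigma)^{\ab}$ torsion-free?
\end{qst}

The homeomorphisms constructed below are not known to have finite Hofer energy, which suggests a second problem.

\begin{qst}
Does the group of hameomorphisms have proper subgroups of finite index?
\end{qst}

Section \ref{sec:arcs} studies a hyperbolic graph attached to four points of a surface. Section \ref{sec:proof} contains the proof of Theorem \ref{thm:qm}, and Section \ref{sec:quot} deduces the other results from it.

\section{Arc Graphs}\label{sec:arcs}

In this section and the next, $\Sigma$ is closed. A \textbf{configuration} is a subset $x\subset\Sigma$ with four elements, called the marked points.

\begin{defn}
The vertices of the graph $X_x$ are the topologically embedded arcs which join two distinct marked points and contain no other marked point. Two vertices are adjacent if they meet only in marked points.
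\end{defn}

Arcs are not taken up to isotopy. Every homeomorphism $h$ induces an isometry $X_x\to X_{hx}$. We write $d$ for the distance and
\[
(a|b)_c=\tfrac12\big(d(a,c)+d(b,c)-d(a,b)\big)
\]
for the Gromov product. We use freely the basic facts on hyperbolic spaces \cite[III.H]{bh}: $(a|b)_c$ is the distance from $c$ to a geodesic $[a,b]$ up to a bounded error, every triangle has a centre close to its three sides, and quasi-geodesics stay close to geodesics. In this section ``close'' and ``bounded'' refer to absolute constants.

\begin{lem}\label{lem:hyp}
The graphs $X_x$ are connected and $\delta$-hyperbolic for an absolute constant $\delta\geq1$. Moreover:
\begin{enumerate}
\item[(i)] every point of a geodesic $[\alpha,\beta]$ is close to a vertex contained in $\alpha\cup\beta$;
\item[(ii)] if $\alpha\cap\beta$ has $n$ components, then $d(\alpha,\beta)\le2n+2$.
\end{enumerate}
\end{lem}

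\begin{proof}
Let $Z\subset\Sigma$ be an embedded finite graph with first Betti number at most one. Its complement has at most two components. Among any three marked points, two are therefore accessible from the same component. This gives a vertex which meets $Z$ only in marked points and avoids one prescribed marked point. In particular, vertices contained in $Z$ are at distance at most $2$.

A unicorn of $(\alpha,\beta)$ is a vertex $a\cup b$, where $a\subset\alpha$ starts at an endpoint $p$ of $\alpha$, $b\subset\beta$ starts at an endpoint $q\ne p$ of $\beta$, and $a\cap b$ is their common unmarked final point. Let $U(\alpha,\beta)$ consist of $\alpha$, $\beta$ and the unicorns. If $d(\alpha,\beta)\le1$, then $U(\alpha,\beta)=\{\alpha,\beta\}$.

Fix $p\neq q$ as above, and parametrise $\alpha$ and $\beta$ by $[0,1]$ starting from these points. For $\theta\in[-1,1]$, let $(t,s)\in[0,1]^2$ be the largest pair with
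\[
t-s=\theta,\qquad \alpha[0,t)\cap\beta[0,s)=\emptyset .
\]
It depends continuously on $\theta$ and is never $(0,0)$. The graph $Z_\theta=\alpha[0,t]\cup\beta[0,s]$ has first Betti number at most one. It contains $\alpha$ if $t=1$, it contains $\beta$ if $s=1$, and it contains a unicorn otherwise. Every unicorn with ends $p,q$ is some $Z_\theta$.

Choose a vertex meeting $Z_\theta$ only in marked points, and avoiding $p$ if $t=0$ and $q$ if $s=0$. It also meets $Z_{\theta'}$ only in marked points for $\theta'$ near $\theta$. By compactness, $\alpha$, $\beta$ and all unicorns with ends $p,q$ are connected within $U(\alpha,\beta)$ by steps of length at most $2$. Each component of $\alpha\cap\beta$ contains the junction of at most one such unicorn, which proves connectedness and (ii).

Now let $u=a\cup b$ be a unicorn with ends $p,q$, and let $\gamma$ be any vertex. Suppose first that $\gamma$ has an endpoint outside $\{p,q\}$. Either $\gamma$ is adjacent to $u$, or we may follow $\gamma$ from that endpoint until it first meets $u$, say in $a$, and then follow $a$ to $p$. This gives an element of $U(\alpha,\gamma)$ whose union with $u$ is a tree. In all cases $u$ is within distance $2$ of $U(\alpha,\gamma)\cup U(\gamma,\beta)$.

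If $\gamma$ joins $p$ to $q$, choose a vertex $\gamma^*$ disjoint from $\gamma$. Apply the previous argument to $u$ and $\gamma^*$, and then to the resulting unicorn and $\gamma$. This shows that $u$ is within distance $5$ of $U(\alpha,\gamma)\cup U(\gamma,\beta)$.

The $1$-neighbourhoods of the sets $U(\alpha,\beta)$ are thus connected, form uniformly slim triangles, and are bounded when $d(\alpha,\beta)\le 1$. By \cite[Proposition 3.1]{bow}, a connected graph with such a family of subgraphs is hyperbolic, and the subgraphs are at bounded Hausdorff distance from geodesics, with constants depending only on the given ones. This also proves (i).
\end{proof}

\begin{defn}
Let $\Delta\subset\Sigma$ be the interior of a closed disc, let $K_1,K_2,K_3\subset\Delta$ be disjoint closed discs, and put $K_0=\Sigma\setminus\Delta$. We call the $K_i$ \textbf{islands} and their common complement $Y$ a \textbf{frame}. The \textbf{box} of $Y$ is the set of configurations with one point in the interior of each island. A \textbf{crossing} is an arc which joins two different islands and has its interior in $Y$.
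\end{defn}

Let $x$ lie in the box of $Y$, and number its points so that $x_i\in K_i$. A \textbf{simple extension} of a crossing $\tau$ from $K_i$ to $K_j$ is a vertex of $X_x$ which contains $\tau$ and is contained in $K_i\cup\tau\cup K_j$. Let $W_x\subset X_x$ be the set of all simple extensions. Every vertex $\gamma$ contains a crossing, and we let $\pi\gamma\in W_x$ be a simple extension of one of its crossings.

\begin{lem}\label{lem:gate}
The following hold.
\begin{enumerate}
\item[(i)] If the intersection of two crossings has at most two components, their simple extensions are close. Hence $\pi$ is well defined up to a bounded error, and is a coarsely Lipschitz retraction onto $W_x$.
\item[(ii)] For $\alpha\in W_x$ and $\gamma\in X_x$, the vertex $\pi\gamma$ is close to $[\alpha,\gamma]$.
\item[(iii)] Suppose that $x$ also lies in the box of a frame $Y'$, with $x_i\in K_i'$ and with retraction $\pi'$. If $K_i\cap K_j'\ne\emptyset$ for some $i\ne j$, then $\pi'(W_x)$ is bounded.
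\end{enumerate}
\end{lem}

\begin{proof}
(i) The complement of $K_i\cup\tau\cup K_j$ is connected, so it contains a vertex $\tau^*$. This vertex is adjacent to all simple extensions of $\tau$. For two different crossings, choose extensions whose intersection has boundedly many components, and apply Lemma \ref{lem:hyp}(ii). The last assertion follows, since two crossings of the same vertex, or of adjacent vertices, have empty or connected intersection.

(ii) A coarsely Lipschitz retract of a hyperbolic graph is quasiconvex. A centre $z$ of the triangle $(\alpha,\pi\gamma,\gamma)$ is therefore close to $W_x$, and so to $\pi z$. By Lemma \ref{lem:hyp}(i), $z$ is also close to a vertex $u\subset\pi\gamma\cup\gamma$. Every crossing of $u$ is a crossing of $\gamma$, so $\pi z$ is close to $\pi\gamma$. Thus $\pi\gamma$ is close to $z$.

(iii) The island $K_i$ meets both $K'_i$ and $K'_j$, so it contains a crossing $\tau'$ of $Y'$. Every element of $W_x$ either avoids $K_i$, or is adjacent to a vertex $\tau^*$ which does. The $Y'$-crossings of a vertex avoiding $K_i$ are disjoint from $\tau'$, and we conclude by (i).
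\end{proof}

We now transfer these graphs to the group $\GG$. Let $\nu$ be the $\GG$-invariant probability measure on configurations induced by $\omega$. Fix a Riemannian metric on $\Sigma$, and let $o_x\in X_x$ be a minimising geodesic segment joining a closest pair of marked points. At almost every $x$ this segment is unique and depends continuously on $x$. The intersection of two minimising segments has at most two components. For $g,g'\in\GG$ put
\[
g_x=g(o_{g^{-1}x})\in X_x,\qquad d_x(g,g')=d(g_x,g'_x).
\]
These are $\delta$-hyperbolic pseudometrics on $\GG$, and $d_{hx}(hg,hg')=d_x(g,g')$. Their Gromov products are written $(g|g')^x_{h}$.

The function $x\mapsto d_x(g,g')$ is $\nu$-measurable. Indeed, up to a null set, $\{d_x(g,g')\le n\}$ is the projection of a Borel set of configurations equipped with $n+1$ parametrised arcs, and analytic sets are measurable.

\section{Proof of Theorem \ref{thm:qm}}\label{sec:proof}

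We first build a ray in $\GG$ and show that its long pieces are rigid. We then group the translates of these pieces into classes, give each class a weight in $[0,1]$, and count the classes whose weight exceeds a threshold $t$.

Choose the metric to be Euclidean on a small convex chart in $B$. In this chart take three congruent closed squares $K_1,K_2,K_3$ in a row, inside an open rectangle $\Delta$. Make the gaps so thin that the resulting frame $Y$ satisfies
\begin{equation}\label{eq:thin}
\mathrm{Area}(Y)<\tfrac13\mathrm{Area}(K_i),\qquad i=0,\dots,3.
\end{equation}
Let $\KK$ be its box and $m=\nu(\KK)>0$. From now on, bounds may depend on these choices.

Let $T$ and $T'$ be smooth area-preserving right Dehn twists supported in $Y$, about curves enclosing $K_1\cup K_2$ and $K_2\cup K_3$ respectively. We take each to be the identity on the convex hull of the two squares it encloses. Put $T_i=T$ for odd $i$ and $T_i=(T')^{-1}$ for even $i$, and define
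\[
w_0=1,\qquad w_i=w_{i-1}T_i^{\,i+1}\in\Ham_c(B,\omega).
\]
These maps fix the islands pointwise. Their braid types are the initial parts of the infinite braid in the introduction.

Let $\mathcal F$ be the Farey graph of essential simple closed curves in $Y$, and let $s_i\in\mathcal F$ be the image under $w_i$ of the core curve of $T_i$. The $s_i$ are the successive convergents of a continued fraction with partial quotients $2i+2$, so they form a geodesic. The edges of $\mathcal F$ separating $s_i$ from $s_j$ are arranged in fans. For $i+1<l<j-1$, exactly $2l+3$ of them contain $s_l$, while a vertex outside the sequence lies on at most two of them.

For $x\in\KK$, we identify $\mathcal F$ with the curve graph of $\Delta\setminus x$. Every vertex of $X_x$ has an endpoint in $\Delta$. The ordinary subsurface projection of isotopy classes \cite[Section 2]{mm} therefore gives a coarsely Lipschitz map $\mathrm{sl}:X_x\to\mathcal F$.

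\begin{lem}\label{lem:ray}
For $x\in\KK$, the sequence $(w_i)_x$ is a uniform quasi-geodesic which stays close to $W_x$. Moreover, there is a constant $c$ such that
\[
\abs[\big]{(g|w_j)^x_{w_i}-(g|w_j)^y_{w_i}}\le c
\]
for all $g\in\GG$, all $i,j$ and all $x,y\in\KK$.
\end{lem}

\begin{proof}
The straight segments $[x_1,x_2]$ and $[x_2,x_3]$ belong to $W_x$ and are close to $o_x$. They are fixed by $T$ and $T'$ respectively, and $w_i$ preserves $W_x$. Hence $(w_i)_x=w_i(o_x)$ is close to $W_x$, and consecutive terms are close. Since $\mathrm{sl}((w_i)_x)$ is close to $s_i$, the sequence is a quasi-geodesic.

By Lemma \ref{lem:gate}(ii), the product $(g|w_j)^x_{w_i}$ changes by a bounded amount if the three vertices are replaced by their images under $\pi$. Choose a homeomorphism $k$ supported in the interiors of the islands with $kx=y$. For any $f\in\GG$, the vertices $k(\pi f_x)$ and $\pi f_y$ are simple extensions of crossings which lie in the images under $f$ of two minimising segments. They are close by Lemma \ref{lem:gate}(i). As $k:X_x\to X_y$ is an isometry, the estimate follows.
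\end{proof}

\begin{lem}\label{lem:rigid}
For every $C$ there is an integer $C'$ with the following property. Let $h\in\GG$ and $x\in\KK\cap h\KK$, and suppose that
\[
d_x(hw_i,w_{i'})\le C,\qquad d_x(hw_j,w_{j'})\le C,\qquad j-i\ge2C'.
\]
Then an island of $Y$ and an island of $hY$ are disjoint if they contain different points of $x$. Furthermore, every $l\in[i+C',j-C']$ lies between $i'$ and $j'$ and satisfies $d_x(hw_l,w_l)\le C'$.
\end{lem}

\begin{proof}
The vertices $(w_{i'})_x$ and $(w_{j'})_x$ are far apart, and are near the simple extensions of both frames. The first assertion then follows from Lemma \ref{lem:gate}(iii).

Next we identify the two Farey graphs. If $\Sigma$ is a sphere, both are the curve graph of $\Sigma\setminus x$. Otherwise, $\Delta$ and $h\Delta$ are discs containing three marked points each. If they were not isotopic relative to $x$, the curve $\partial(h\Delta)$ would cut $\Delta\setminus x$ essentially. Each $(hw_l)_x$ is close to a vertex disjoint from this curve, so the points $\mathrm{sl}((hw_l)_x)$ would form a bounded set. This is impossible, since $s_{i'}$ and $s_{j'}$ are far apart.

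We may therefore regard $hs_l$ as a sequence in $\mathcal F$, with $hs_i$ and $hs_j$ at distance bounded in terms of $C$ from $s_{i'}$ and $s_{j'}$. A separating edge meets every path between the two vertices it separates. Moving these vertices by a bounded amount thus changes the set of separating edges only at bounded distance from them. Consequently, for $l$ far from $i$ and $j$, the vertex $hs_l$ lies on exactly $2l+3$ edges separating $s_{i'}$ from $s_{j'}$, and is far from both. Hence $hs_l=s_l$, with $l$ between $i'$ and $j'$.

Finally, $(hw_l)_x$ is at distance bounded in terms of $C$ from some $(w_{l'})_x$, by stability of quasi-geodesics. Applying $\mathrm{sl}$ bounds $\abs{l-l'}$, and hence $d_x(hw_l,w_l)$.
\end{proof}

We shall choose constants $R$, $D$ and $L\in\N$, in this order, each large in terms of the previous ones.

\begin{defn}
A \textbf{pattern} of type $v\in\N$ is a pair $\xi=(h,v)$ with $h\in\GG$. Its frame is $hY$, its box is $\KK_\xi=h\KK$, and its terms are the $hw_i$ with $\abs{i-4vL}\le L$. The first, middle and last terms are denoted by $\xi^-$, $\xi^0$ and $\xi^+$.
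\end{defn}

For $g\in\GG$ set
\[
b_\xi^\pm(g)=\sup_{x\in\KK_\xi}\,(g|\xi^\mp)^x_{\xi^\pm}.
\]
By Lemma \ref{lem:ray}, every $x\in\KK_\xi$ realises this supremum up to $c$. We say that $g$ is \textbf{before} $\xi$ if $b^-_\xi(g)\le R$, and \textbf{after} $\xi$ if $b_\xi^+(g)\le R$. For large $L$ these conditions exclude each other. Let $\PP(g,g')$ be the set of patterns with $g$ before and $g'$ after.

These conditions are only coarse, so we smooth them. Take $\varepsilon>0$ with $e^{2\varepsilon\delta}\le2$, and put
\[
\ell^\pm_\xi(g,g')=\frac1m\int_{\KK_\xi}\exp\big(-\varepsilon(g|g')^x_{\xi^\pm}\big)\,d\nu(x).
\]
Let $\rho_\xi^\pm(g,g')$ be the infimum of $\sum_{i=1}^n\ell^\pm_\xi(g_{i-1},g_i)$ over all chains $g=g_0,\dots,g_n=g'$ with $n\ge1$. This function satisfies the triangle inequality, and
\begin{equation}\label{eq:frink}
\tfrac12\ell_\xi^\pm\le\rho_\xi^\pm\le\ell_\xi^\pm .
\end{equation}
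The lower bound is Frink's argument, applied for each $x$ and then integrated. The integrand $E$ satisfies $E(g,g'')\le\sqrt2\max\{E(g,g'),E(g',g'')\}$. A chain of total weight $S$ splits into one link and at most two subchains of weight at most $S/2$. Induction then gives $E(g_0,g_n)\le2S$.

By Lemma \ref{lem:ray} there is $R_0$ such that $(w_i|w_k)^x_{w_j}\le R_0$ for $i\le j\le k$ and $x\in\KK$. Put $\Lambda=4e^{\varepsilon R_0}$ and $R_1=\varepsilon^{-1}\log\Lambda+c$, and define
\[
F_\xi^\pm(g)=\min\big\{1,\max\{0,\Lambda\rho^\pm_\xi(g,\xi^\mp)-1\}\big\}.
\]
From \eqref{eq:frink} we obtain
\begin{gather}
F^\pm_\xi(g)=1\ \text{ if }b^\pm_\xi(g)\le R_0,\qquad F^\pm_\xi(g)=0\ \text{ if }b^\pm_\xi(g)\ge R_1,\label{eq:cut}\\
\abs{F_\xi^\pm(g)-F_\xi^\pm(g')}\le\Lambda\,\ell^\pm_\xi(g,g').\label{eq:lip}
\end{gather}
We fix $R$ exceeding $R_1+c$ by a large multiple of $\delta$. The \textbf{weight} of a pattern is
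\[
\Phi_\xi(g,g')=\min\{F^-_\xi(g),F_\xi^+(g')\}.
\]
It vanishes unless $\xi\in\PP(g,g')$.

Let $\xi\in\PP(g,g')$ and $x\in\KK_\xi$. For large $L$, hyperbolicity shows that the terms of $\xi$ run along a subsegment of $[g_x,g'_x]$, in the direction from $g_x$ to $g'_x$. Their Hausdorff distance from this subsegment is at most a constant $C_1$, which does not depend on $D$ or $L$.

Call two patterns \textbf{linked} if $d_x(\xi^0,\eta^0)\le D$ for some $x\in\KK_\xi\cap\KK_\eta$. This relation does not refer to $g$ and $g'$.

\begin{lem}\label{lem:link}
For suitable $D$ and $L$, being linked is an equivalence relation on each $\PP(g,g')$, and linked elements of $\PP(g,g')$ have the same type.
\end{lem}

\begin{proof}
Let $C'$ be given by Lemma \ref{lem:rigid} for $C=2C_1$. Suppose that $\xi,\eta\in\PP(g,g')$ satisfy $d_x(\xi^0,\eta^0)\le2D$ for some $x$ in both boxes. If $L$ is large in terms of $D$, the two terms of $\eta$ lying $C'$ steps from $\eta^0$ are within $2C_1$ of terms of $\xi$. Translate so that the frame of $\xi$ is $Y$, and apply Lemma \ref{lem:rigid}. The index of $\eta^0$ is then an index of $\xi$, so the types agree and $d_x(\xi^0,\eta^0)\le C'$. Also, each island of either pattern is contained in the union of the frame and the corresponding island of the other.

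Let $y$ be any other configuration in both boxes. By Lemma \ref{lem:ray}, the projections of $\eta^0_y$ and $\xi^0_y$ to $[\xi^-_y,\xi^+_y]$ are at distance at most $C'+2c$, up to an error depending only on $\delta$. Both vertices are within $C_1$ of $[g_y,g'_y]$, along which $\xi$ runs. Hence $d_y(\xi^0,\eta^0)$ is bounded by a constant independent of $D$ and $L$. We choose $D$ larger than this constant, than $C'$ and than $2C_1+1$.

Now suppose that $\eta$ is linked to both $\xi$ and $\zeta$. By \eqref{eq:thin}, the interior of each island of $\eta$ meets the interiors of the two corresponding islands in a common point. So some $y$ lies in all three boxes. We have just shown that $d_y(\xi^0,\eta^0)$ and $d_y(\eta^0,\zeta^0)$ are at most $D$. Thus $d_y(\xi^0,\zeta^0)\le2D$, and the first paragraph improves this to $C'\le D$.
\end{proof}

We fix $L$ large enough for all the arguments of this section. The constants below may depend on it.

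Let $S\subset\PP(g,g')$ consist of pairwise unlinked patterns, and fix $x$. The vertices $\xi_x^0$, for those $\xi\in S$ whose box contains $x$, are $D$-separated and lie within $C_1$ of a geodesic. Hence there is $C_2$ such that, for all $z\in X_x$,
\begin{equation}\label{eq:pack}
\sum_{\xi\in S,\ x\in\KK_\xi}\exp\big(-\varepsilon\,d(\xi^0_x,z)\big)\le C_2 .
\end{equation}
In particular $\PP(g,g')$ has finitely many classes. To see this, choose $s$ with $\nu\{d_x(g,g')>s\}<m/2$. On at least half of each box we have $d(\xi_x^0,g_x)\le s+C_1$, and it suffices to integrate \eqref{eq:pack} with $z=g_x$.

\begin{defn}
Let $M(g,g')\in V$ be the function whose value at $(t,v)$ is the number of classes of type $v$ in $\PP(g,g')$ which contain a pattern with $\Phi_\xi(g,g')>t$. We set
\[
Q(g,g')=M(g,g')-M(g',g),\qquad Q(g)=Q(1,g).
\]
\end{defn}

All the ingredients are equivariant, so $Q(hg,hg')=Q(g,g')$. The next lemma therefore says that $Q$ is a quasimorphism.

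\begin{lem}
The norm of $Q(g_0,g_1)+Q(g_1,g_2)+Q(g_2,g_0)$ is bounded independently of $g_0,g_1,g_2\in\GG$.
\end{lem}

\begin{proof}
Write $\approx$ for equality in $V$ up to a bounded error, and let $\{i,j,k\}=\{0,1,2\}$. For each $x$, choose a centre $z_x$ of the triangle with vertices $(g_0)_x,(g_1)_x,(g_2)_x$. Let $\mathcal A_i$ be the set of patterns with $g_i$ before and $g_j,g_k$ after. Let $\mathcal A_i'$ be the set of patterns with $g_i$ after and $g_j,g_k$ before. For $S\subset\PP(g_i,g_j)$, define $M_{ij}[S]$ like $M(g_i,g_j)$, using only the patterns in $S$.

We claim first that
\begin{equation}\label{eq:split}
M(g_i,g_j)\approx M_{ij}[\mathcal A_i]+M_{ij}[\mathcal A_j'].
\end{equation}
Along the geodesic from $(g_i)_x$ to $(g_j)_x$, a pattern of $\mathcal A_i$ ends before $z_x$, and a pattern of $\mathcal A_j'$ begins after $z_x$. This holds up to an error independent of $L$. Since $L$ is large, two such patterns are never linked.

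It remains to consider the patterns with $\Phi_\xi(g_i,g_j)>0$ for which $g_k$ is neither before nor after. For such a pattern and every $x\in\KK_\xi$, both products $(g_k|\xi^\mp)^x_{\xi^\pm}$ exceed $R-c$. On the other hand $b^-_\xi(g_i)$ and $b^+_\xi(g_j)$ are less than $R_1$. By the choice of $R$, the projection of $(g_k)_x$ to $[\xi^-_x,\xi^+_x]$ is close to $z_x$. Thus $d(\xi_x^0,z_x)$ is bounded on the whole box. By \eqref{eq:pack}, each $x$ lies in boundedly many boxes of any pairwise unlinked family of such patterns. Every box has measure $m$, so these patterns meet boundedly many classes. Each class contributes at most $1$ to the error, which proves \eqref{eq:split}.

We claim next that
\begin{equation}\label{eq:leg}
M_{ij}[\mathcal A_i]\approx M_{ik}[\mathcal A_i].
\end{equation}
The two sides involve the same classes. A class of type $v$ contributes the indicator function of $[0,\phi)\times\{v\}$, where $\phi$ is the supremum of its weights. By \eqref{eq:lip}, the norm of the difference is at most
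\[
\Lambda\sup_S\sum_{\xi\in S}\ell^+_\xi(g_j,g_k),
\]
where $S$ ranges over the systems of representatives of the classes in $\mathcal A_i$. For $\xi\in\mathcal A_i$ and $x\in\KK_\xi$, the vertex $\xi^0_x$ is near both sides of the triangle issuing from $(g_i)_x$. Hence $(g_j|g_k)^x_{\xi^+}\ge d(\xi^0_x,z_x)-C_3$ for a constant $C_3$. Summing the integrands and using \eqref{eq:pack}, we get
\[
\sum_{\xi\in S}\ell_\xi^+(g_j,g_k)\le e^{\varepsilon C_3}C_2/m .
\]
This proves \eqref{eq:leg}. The same argument with $F^-$ gives $M_{ji}[\mathcal A_i']\approx M_{ki}[\mathcal A_i']$.

There are therefore $P_i,P_i'\in V$ with $M(g_i,g_j)\approx P_i+P_j'$ for all $i\ne j$. Then $Q(g_i,g_j)\approx(P_i-P_i')-(P_j-P_j')$, and the cyclic sum cancels.
\end{proof}

We finish by checking the two properties in Theorem \ref{thm:qm}.

\begin{lem}
The map $Q$ vanishes on a $C^0$-neighbourhood of the identity.
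\end{lem}

\begin{proof}
Choose a compact set of measure greater than $1-m$ at whose points $x\mapsto o_x$ is continuous. Let $x$ lie in this set, and let $g$ be sufficiently near the identity. Then $o_x$ and $g_x$ lie in a common closed disc which misses two of the marked points, so $d_x(1,g)\le2$. By compactness, one neighbourhood of the identity works for all such $x$. Every box contains one of them, so $\PP(1,g)$ and $\PP(g,1)$ are empty.
\end{proof}

\begin{lem}
For $r=w_{(4n+2)L}$ we have $Q(r)=u_n$.
\end{lem}

\begin{proof}
For $v\le n$, the pattern $(1,v)$ has weight $\Phi(1,r)=1$, by \eqref{eq:cut} and the choice of $R_0$.

Conversely, let $\xi=(h,v)$ belong to $\PP(1,r)$ or to $\PP(r,1)$. By \eqref{eq:thin} there is $x\in\KK_\xi$ whose points all lie in the interiors of the islands $K_0,\dots,K_3$. Suppose that two of them lie in the same island. This island then contains a vertex made of boundedly many minimising segments. That vertex is close to $o_x$ by Lemma \ref{lem:hyp}(ii), and is fixed by $r$. So $d_x(1,r)$ is bounded independently of $L$ and $n$. This is impossible for large $L$, since $\xi$ runs along $[o_x,r_x]$. Hence $x\in\KK$.

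The terms of $\xi$ now lie at bounded distance from the quasi-geodesic $w_0,\dots,w_{(4n+2)L}$, with a bound independent of $D$, $L$ and $n$. By Lemma \ref{lem:rigid}, every index $l$ of $\xi$ away from its ends satisfies $l\le(4n+2)L$, and $d_x(hw_l,w_l)$ is at most a constant which we may assume smaller than $D$. Thus $\xi$ runs from $1$ towards $r$, its type is at most $n$, and it is linked to $(1,v)$. It follows that $M(1,r)=u_n$ and $M(r,1)=0$.
\end{proof}

This completes the proof of Theorem \ref{thm:qm}.

\section{The quotients of $G(\Sigma)$}\label{sec:quot}

We now allow $\Sigma$ to have boundary, and write $G=G(\Sigma)$. We use Fathi's fragmentation theorem \cite[Section 6]{fat}: $G$ is generated by elements supported in discs of arbitrarily small diameter. We also use that an element compactly supported in a small open disc can be conjugated in $G$ into any open disc of larger area. The first assertion below is well known, see \cite{fat,chs1}.

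\begin{lem}\label{lem:cot}
Every non-trivial normal subgroup of $G$ contains $[G,G]$. The group $G^{\ab}$ is cotorsion.
\end{lem}

\begin{proof}
Let $f$ belong to a normal subgroup $N$ and displace a disc $U$. If $a,b$ are supported in $U$, then $[a,b]=[[a,f],b]\in N$. By conjugation, the same holds in every disc of sufficiently small area. Two elements supported in discs of small diameter either commute or are supported in a common such disc. So $G/N$ is abelian by fragmentation.

The group $\Q$ has generators $e_n=1/n!$ and relations $e_n=(n+1)e_{n+1}$. An abelian group is therefore cotorsion if and only if every system
\[
y_n-(n+1)y_{n+1}=c_n,\qquad n\in\N,
\]
has a solution. Given $c_n\in G^{\ab}$, choose disjoint discs converging to an interior point. By fragmentation and conjugation, $c_n$ has a representative $f_n$ supported in the $n$-th disc. The infinite products $y_n=\prod_{l\ge n}f_l^{\,l!/n!}$ belong to $G$, and $y_n=f_n\,y_{n+1}^{\,n+1}$.
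\end{proof}

\begin{lem}\label{lem:theta}
There is a homomorphism $\Theta$ from $G$ onto a torsion-free abelian group $A$ with the following properties.
\begin{enumerate}
\item[(i)] $A$ contains a free abelian subgroup $F$ of rank $\cc$ with $A/F$ torsion-free.
\item[(ii)] There are $\cc$ elements of $G^{\ab}$ which are divisible by every positive integer and have linearly independent images in $A$.
\end{enumerate}
\end{lem}

\begin{proof}
Embed $\Sigma$ in a closed surface, and fix an interior point $p$ of $\Sigma$. We choose inductively disjoint discs $B_n\subset\Sigma$ converging to $p$, quasimorphisms $Q_n$, numbers $C_n\geq1$ and maps $r_n\in\Ham_c(B_n,\omega)$. Call a sequence of exponents $k=(k_l)$ admissible if $k_l\in\{0,1,l!\}$ for all $l$.

Given $B_n$, with $p\notin\overline{B_n}$, take $Q_n$ from Theorem \ref{thm:qm}. Let $C_n$ bound both its defect and the norms of its values on the finitely many products $\prod_{l<n}r_l^{k_l}$ with admissible exponents. Choose an integer $N_n\ge nC_n$, and then $r_n$ with $Q_n(r_n)=u_{N_n}$. Finally, require all later discs to lie in a neighbourhood of $p$ so small that $Q_n$ vanishes on every element supported in it.

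For admissible $k$, the product $g_k=\prod_l r_l^{k_l}$ belongs to $G$. Splitting it into the factors with $l<n$, $l=n$ and $l>n$ gives
\begin{equation}\label{eq:eval}
\norm{Q_n(g_k)-k_nu_{N_n}}\le(k_n+3)C_n .
\end{equation}
Define
\[
\widehat A=V^{\N}\big/\{(f_n):\ \sup_n\norm{f_n}/C_n<\infty\},\qquad\Theta(g)=[(Q_n(g))_n].
\]
The group $\widehat A$ is torsion-free and $\Theta$ is a homomorphism. Let $A$ be its image.

Choose $\cc$ infinite subsets $I_\alpha\subset\N$ with pairwise finite intersections, and put
\[
g_\alpha=\prod_{n\in I_\alpha}r_n,\qquad g_\alpha'=\prod_{n\in I_\alpha}r_n^{\,n!}.
\]

(i) Suppose that a finite sum $\sum_\alpha m_\alpha\Theta(g_\alpha)$ equals $q\cdot[(a_n)]$, where $q\ge0$ is an integer. Fix $\alpha$. By \eqref{eq:eval}, for large $n\in I_\alpha$ we have
\[
\norm{m_\alpha u_{N_n}-qa_n}=O(C_n).
\]
If $m_\alpha\notin q\Z$, the function on the left takes non-zero integer values on a set of measure $N_n\ge nC_n$, a contradiction. Hence every $m_\alpha$ belongs to $q\Z$. The case $q=0$ shows that the $\Theta(g_\alpha)$ freely generate a subgroup $F$. The cases $q>0$ show that $A/F$ is torsion-free.

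(ii) Each $r_n$ has a divisible class in $G^{\ab}$, because the abelianisation of $\Ham_c(B_n,\omega)$ is $\R$ \cite{ban}. For any $q\geq1$, the product of the factors of $g'_\alpha$ with $n\ge q$ is a $q$-th power. So the class of $g'_\alpha$ is divisible by $q$. Consider a finite sum $\sum_\beta m_\beta Q_n(g'_\beta)$ with $m_\alpha\ne0$. For large $n\in I_\alpha$, its norm is at least $n!\,(n-1)C_n-O(C_n)$ by \eqref{eq:eval}. Hence the $\Theta(g'_\alpha)$ are independent.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quot}]
The group $G$ has cardinality $\cc$, and quotients of cotorsion groups are cotorsion \cite[\S54]{fuc}. Lemma \ref{lem:cot} therefore gives one implication.

Conversely, let $H$ be cotorsion of cardinality at most $\cc$, and choose a surjection $F\to H$. Since $A/F$ is torsion-free, $\Ext(A/F,H)=0$, so this surjection extends to $A$. Its composition with $\Theta$ maps $G$ onto $H$. The kernel is non-trivial because $G$ is not abelian.
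\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ab}]
Let $H$ be the quotient of $G^{\ab}$ by its torsion. It is torsion-free and cotorsion. Such a group is algebraically compact, and is determined up to isomorphism by the rank of its maximal divisible subgroup together with the dimensions of $H/pH$ over $\Z/p$, for all primes $p$ \cite[\S\S40, 54]{fuc}. For $\prod_\N\Z/\bigoplus_\N\Z$, which is also torsion-free and cotorsion, all these invariants equal $\cc$ by a theorem of Balcerzyk \cite[\S42]{fuc}.

For $H$ they are at most $\cc$. The homomorphism $\Theta$ factors through $H$, and $F/pF$ injects into $A/pA$ by Lemma \ref{lem:theta}(i). Hence $H/pH$ has dimension $\cc$. In a torsion-free group, the elements divisible by every positive integer form the maximal divisible subgroup. This subgroup has rank $\cc$ by Lemma \ref{lem:theta}(ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
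By Theorem \ref{thm:quot}, $G$ surjects onto the direct sum of $\cc$ copies of $\Z/k$, which has $2^{\cc}$ subgroups of index $k$. A homomorphism onto $\Z/k$ kills all $k$-th powers, and in particular all one-parameter subgroups. Its existence also shows that $G^{\ab}$ is not divisible.
\end{proof}

\end{document}
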